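# Screening of hubs and new critical exponents for scale-free percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical exponents of scale-free percolation on $\mathbb Z^d$, the spatial version of the rank-1 inhomogeneous random graph. The vertices carry i.i.d. weights with power-law exponent $\tau>3$, and $x$ and $y$ are joined at rate $\lambda W_xW_y|x-y|^{-d-\sigma}$, where $0<\sigma<\min(1,d/3)$. Up to constant factors, the critical cluster size has tail $n^{-1/\delta}$, the percolation probability grows as $(\lambda-\lambda_c)^{1/(\delta-1)}$, and the mean cluster size diverges as $(\lambda_c-\lambda)^{-1}$. Here $\delta=2$ when $\tau>\tau_*=4-3\sigma/(d-\sigma)$. When $\tau<\tau_*$, the exponent $\delta$ is the larger root of
$$(\delta+1)\bigl(d(\delta-1)-\sigma\delta\bigr)=(\tau-1)\bigl(d(\delta-1)-\sigma\bigr).$$
For rank-1 graphs without geometry, $\delta$ is determined by the degree distribution. Here it is not, however large the dimension, because most edges of a hub are redundant. The proofs require no small parameter.

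*MSC:* 60K35, 05C80, 82B27. *Keywords:* critical exponents, inhomogeneous networks, long-range percolation, universality classes.

## 1. Introduction

Vertices of very large degree can change the nature of the phase transition in a random graph. For graphs without geometry this is well understood. In the Norros–Reittu model [21], two vertices are joined with probability roughly proportional to the product of their weights. For weights with power-law exponent $\tau\in(3,4)$, Bhamidi, van der Hofstad and van Leeuwaarden [5] identified the scaling limit of the largest critical clusters, which have size of order $n^{(\tau-2)/(\tau-1)}$, as one of the multiplicative coalescents of Aldous and Limic [2]. Correspondingly, a typical vertex lies in a critical cluster of size at least $k$ with probability about $k^{-1/\delta}$, where $\delta=\tau-2$, while $\delta=2$ for $\tau>4$ [15]. In this theory, which goes back to predictions in [9], the degree distribution decides the universality class.

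Many networks also have geometry, and hence many short cycles. Deijfen, van der Hofstad and Hooghiemstra [10] introduced *scale-free percolation* to combine the Norros–Reittu model with long-range percolation. It is a lattice counterpart of geometric inhomogeneous random graphs [6]. To our knowledge, its critical exponents have not been determined for any power-law weight distribution.

We determine them here for $\sigma<\min(1,d/3)$, a range in which unweighted long-range percolation has mean-field exponents. One might therefore expect the exponents of a rank-1 graph with the same degrees. We find instead a new family of universality classes, which depend on the dimension and on the decay of the edge probabilities.

### 1.1. Model

Let $|\cdot|$ be the supremum norm on $\mathbb Z^d$, and let $\Lambda_r=\{x:|x|\le r\}$. Let $J$ be a symmetric function on $\mathbb Z^d$ with $J(0)=0$ and, for some $c_J>0$,
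$$c_J|x|^{-d-\sigma}\le J(x)\le|x|^{-d-\sigma}\quad(x\ne0),\qquad 0<\sigma<1\wedge(d/3).\tag{1.1}$$
The weights $(W_x)_{x\in\mathbb Z^d}$ are i.i.d. copies of a random variable $W\ge1$ with
$$\mathbb P(W\ge w)\asymp w^{-(\tau-1)}\quad(w\ge1),\qquad\tau>3.\tag{1.2}$$
Given the weights, the pairs $\{x,y\}$ are joined independently, with probabilities
$$p_{xy}=1-\exp\bigl(-\lambda W_xW_yJ(x-y)\bigr).$$
The measure $\mathbb P_\lambda$ averages over both weights and edges. We write $\mathcal C(x)$ for the cluster of $x$ and $\mathcal W(x)=\sum_{y\in\mathcal C(x)}W_y$ for its weight, and we put
$$\theta(\lambda)=\mathbb P_\lambda(|\mathcal C(0)|=\infty),\qquad\lambda_c=\inf\{\lambda:\theta(\lambda)>0\}.$$
By [10, Theorems 3.1 and 4.1], $0<\lambda_c<\infty$.

We write $f\lesssim g$ when $f\le Cg$, and $f\asymp g$ when also $g\lesssim f$. Unless we say otherwise, constants depend only on $d$, $J$, the law of $W$ and fixed auxiliary exponents.

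### 1.2. The critical exponents

Let
$$\tau_*=4-\frac{3\sigma}{d-\sigma},\qquad\kappa(t)=1-\frac{\sigma(t-1)}{d(t-1)-\sigma}.$$
On the interval $[(d+\sigma)/(d-\sigma),2]$, the function $t\mapsto(t+1)\kappa(t)$ increases strictly from $2d/(d+\sigma)<2$ to $\tau_*-1$. For $3<\tau<\tau_*$ there is therefore a unique $\delta$ with
$$(\delta+1)\kappa(\delta)=\tau-1,\qquad\frac{d+\sigma}{d-\sigma}<\delta<2.\tag{1.3}$$
This is the root described in the abstract. For $\tau>\tau_*$ we put $\delta=2$. In both cases we abbreviate
$$\kappa=\kappa(\delta),\qquad D=\sigma\delta/(\delta-1).$$

**Theorem 1.1 (Critical exponents).** *Assume (1.1), (1.2) and $\tau\ne\tau_*$. Then:*

*(a) $\mathbb E_\lambda|\mathcal C(0)|\asymp(\lambda_c-\lambda)^{-1}$ as $\lambda\uparrow\lambda_c$;*

*(b) $\mathbb P_{\lambda_c}(|\mathcal C(0)|\ge n)\asymp n^{-1/\delta}$ for $n\ge1$;*

*(c) $\theta(\lambda)\asymp(\lambda-\lambda_c)^{1/(\delta-1)}$ as $\lambda\downarrow\lambda_c$;*

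*(d) $\mathbb P_{\lambda_c}(0\leftrightarrow x)\asymp|x|^{\sigma-d}$ for $x\neq0$.*

The range $3<\tau<\tau_*$ is nonempty precisely when $\sigma<d/4$, so it occurs in every dimension. For example, $d=2$, $\sigma=1/4$ and $\tau=7/2$ give $\delta=(21+\sqrt{35})/14$.

### 1.3. Clusters of high-weight vertices

A vertex of weight $w$ has expected degree of order $w^{d/(d+\sigma)}$ [10]. Our second result shows that, at criticality, it acts like only $w^\kappa$ ordinary vertices. Since $\kappa<1-\sigma/d<d/(d+\sigma)$, this is a vanishing fraction of its degree. We call this effect *screening*.

**Theorem 1.2 (Effective weight of a hub).** *Under the assumptions of Theorem 1.1, uniformly in $w,n\ge1$,*
$$\mathbb P_{\lambda_c}\bigl(|\mathcal C(0)|\ge n\mid W_0=w\bigr)\asymp1\wedge\bigl(w^\kappa n^{-1/\delta}\bigr).$$

### 1.4. Overview of the proofs

We first explain (1.3) heuristically. Remove the edges longer than $R$ from the critical graph. The mean cluster size is then of order $R^\sigma$. If the critical tail exponent is $\delta$, this mean is carried by clusters of size $R^D$.

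A hub of weight $w$ has about $wR^{-\sigma}$ edges of length about $R$, and a nearby cluster of size $R^D$ receives about $wR^{D-d-\sigma}$ of them. The edges that reach such clusters are thus mostly redundant until $R^{d+\sigma-D}\approx w$. At that scale the hub has $wR^{-\sigma}=w^\kappa$ edges. In a rank-1 graph, $\delta+1$ is the minimum of $3$ and the tail index of the weights. Applying this rule to $W^\kappa$ gives (1.3).

The heuristic is circular, since $\kappa$ depends on $\delta$ and $\delta$ on $\kappa$. The central step, in Section 5, turns the circle into a contraction. A bound on the cluster tail implies a screening bound (Lemma 5.1), and a screening bound implies a bound on the cluster tail (Lemma 5.3). Applying both replaces the constant $A$ in the screening bound by $CA^{\xi^2}$, where $\xi=(\delta+2-\tau)/(\delta-1)$. As $\tau>3$, we have $\xi<1$, and iteration gives bounds that are uniform up to the critical point.

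Sections 2–4 provide the input. Section 2 proves a crude screening bound by isoperimetry. Section 3 uses it to control the graph without long edges, and Section 4 uses it to find the rate at which the mean cluster size diverges. Section 6 completes the proofs of both theorems.

### 1.5. Discussion

*Comparison with rank-1 graphs.* As $\sigma/d\to0$, we have $\tau_*\to4$ and $\delta\to(\tau-2)\wedge2$, in agreement with [5, 15]. For $\sigma>0$, the degrees have tail index $(\tau-1)(d+\sigma)/d$ [10]. Whenever this index is less than $3$, our $\delta$ is strictly larger than that of a rank-1 graph with the same degrees. In particular, for $3\vee\tau_*<\tau<1+3d/(d+\sigma)$ the degrees have infinite third moment, and yet $\delta=2$. It has been argued that embedded scale-free networks recover their nonspatial exponents above an upper critical dimension [22]. For the present embedding, there is no such dimension.

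*Earlier work on spatial models.* Absence of an infinite cluster at criticality for $\sigma<d$ is proved in [11]. For constant weights and $d>3\sigma$, mean-field exponents were obtained for spread-out models by the lace expansion [14], and without a small parameter by Hutchcroft [17, 18]. For marked random connection models, [13] verifies the triangle condition in high dimensions and [8] derives mean-field exponents from it. These works bound the expected degree uniformly in the mark, which excludes hubs.

*Methods.* The truncation and the strategy of Lemma 3.1 and Proposition 3.2 come from [18]. Ideas special to $\sigma<1$, related to those in Lemmas 2.2 and 3.3, appear in [4, 17]. The tree-graph and triangle arguments adapt [1], the count in Lemma 5.3 adapts Burton and Keane [7], and the entropy comparison used when $\delta=2$ follows [12, 16]. The effective weight is analogous to branching capacity [23]. The new ingredients are the screening estimates and the contraction between them.

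*Open cases.* We do not treat $\tau=\tau_*$, where we expect logarithmic corrections, or $1\le\sigma<2\wedge(d/3)$, where we expect the same exponents. Equation (1.3) also has a solution for $\tau\le3$, as long as $\tau<\tau_*$ and the degree tail index exceeds $2$, but our contraction fails there. For $3<\tau<\tau_*$ and Pareto weights, we conjecture that the critical clusters on a large torus have the scaling limit of a rank-1 graph with i.i.d. weights of exponent $\delta+2$.

## 2. Weighted connection probabilities

### 2.1. Notation and basic inequalities

A *kernel* is a symmetric summable function $Q:\mathbb Z^d\to[0,\infty)$ with $Q(0)=0$. Given the weights, the graph $\omega[Q]$ has a Poisson number of edges between $x$ and $y$, with mean $W_xW_yQ(x-y)$, independently over pairs. Our model is $\omega[\lambda J]$ with multiple edges merged. When $Q\le Q'$, we obtain $\omega[Q']$ from $\omega[Q]$ by adding the edges of a conditionally independent $\omega[Q'-Q]$.

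Write $\mathbb P^w$ and $\mathbb E^w$ for the law and expectation when $W_0$ is set equal to $w\ge1$. Define
$$G^w(x)=\mathbb E^w[W_x;0\leftrightarrow x],\quad G(x)=\mathbb E[W_0W_x;0\leftrightarrow x],\quad\chi^w=\|G^w\|_1,\quad\chi=\|G\|_1.$$
Let $\pi^{w,w'}(x)$ be the probability that $0\leftrightarrow x$ when $W_0=w$ and $W_x=w'$, with $\pi^{w,w'}(0)=1$. For $h>0$, place a Poisson number of *marks*, with mean $hW_x$, at each vertex $x$. A cluster is *green* if it carries a mark. Put
$$M^w=\mathbb P^w(\mathcal C(0)\text{ is green}),\qquad M=\mathbb E[M^W],\qquad m=m(h)=\mathbb E[WM^W].$$

Given the weights and the configuration away from $0$, each of the events $\{\mathcal C(0)\text{ is green}\}$, $\{0\leftrightarrow x\}$ and $\{|\mathcal C(0)|=\infty\}$ has a probability of the form $1-e^{-W_0Z}$, with $Z$ not depending on $W_0$. Its $\mathbb P^w$-probability is thus between $1$ and $w$ times its $\mathbb P^1$-probability. Since $\mathbb E[W^2]<\infty$, it follows that
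$$\begin{gathered}M\lesssim M^w\le wM,\qquad m\asymp M,\qquad G(x)\asymp\mathbb P(0\leftrightarrow x),\\ \mathbb E[W_0;|\mathcal C(0)|=\infty]\asymp\mathbb P(|\mathcal C(0)|=\infty).\end{gathered}\tag{2.1}$$

We use three standard tools.

*Disjoint paths.* The configuration is a function of independent variables attached to vertices and to pairs. The van den Berg–Kesten–Reimer inequality states that, for a product measure, the probability that several events occur on disjoint sets of coordinates is at most the product of their probabilities; see [3] for general coordinate spaces. We call it *BK*. After conditioning on the weights of finitely many vertices, it applies to paths that share only those vertices. A factor $W_x$ at the end of a path is included by writing $W_x=\int_0^\infty\mathbb 1\{W_x>t\}\,dt$. Sums over edges are evaluated by the Mecke formula for Poisson processes.

*Removing a cluster.* Condition on a finite cluster $\mathcal C(0)$ and its weights. The remaining graph is the same model on the complement, except that the weight of $z$ has its law tilted by the factor
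$$\exp\Bigl(-W_z\sum_{x\in\mathcal C(0)}W_xQ(x-z)\Bigr).\tag{2.2}$$
The tilted weights are independent and stochastically smaller than $W$.

*Differentiation.* Let $Q_t$ be an increasing family of kernels that is Lipschitz in $\ell^1$, with $\chi<\infty$. In the monotone coupling, $\mathcal W(0)$ jumps by $\mathcal W(y)$ when an edge appears between $x\in\mathcal C(0)$ and $y\notin\mathcal C(0)$. Summing the jump rates and translating $x$ to the origin shows that $\chi$ is absolutely continuous, with
$$\partial_t\chi=\sum_y\partial_tQ_t(y)\,\mathbb E\bigl[W_0W_y\mathcal W(0)\mathcal W(y);0\nleftrightarrow y\bigr].\tag{2.3}$$
Statements about derivatives are understood to hold almost everywhere.

**Lemma 2.1 (Path and tree-graph bounds).** *Let $Q\le Q'$ and $\Delta=Q'-Q$, and let primes refer to $\omega[Q']$. Then*
$$G'^w\le G^w+G^w*\Delta*G',\qquad M'^w\le\chi^w\bigl(h+\|\Delta\|_1m'\bigr),\tag{2.4}$$
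$$1/\chi-\|\Delta\|_1\le1/\chi'\le1/\chi,\tag{2.5}$$
*where $1/\infty=0$. Moreover, for $S>0$,*
$$\mathbb E\bigl[W_0\mathcal W(0);\mathcal W(0)>S\bigr]\le2\,\mathbb E\bigl[(\chi^W)^2\bigl(1\wedge(\chi^W/S)\bigr)\bigr].\tag{2.6}$$

*Proof.* Cut a simple path at its first added edge and apply BK to get (2.4). Cutting at all added edges gives $\chi'\le\sum_{k\ge0}\chi^{k+1}\|\Delta\|_1^k$, and hence (2.5).

For (2.6), take $h=1/S$. The left side is at most $2\sum_x\mathbb E[W_0W_x;0\leftrightarrow x,\ \mathcal C(0)\text{ is green}]$. On the event in this sum, some vertex $z$ has paths to $0$, to $x$ and to a mark that share only $z$. Condition on $W_z$, apply BK, and sum over $x$ and $z$. This gives the bound $2\mathbb E[(\chi^W)^2M^W]$, and $M^w\le1\wedge h\chi^w$. ∎

### 2.2. A first screening bound

Let $\kappa_0=1-\sigma/d$. Fix an exponent $s$ with
$$\frac{2\sigma}{d-\sigma}<s<1,\qquad\mathbb E\bigl[W^{(2+s)\kappa_0}\bigr]<\infty.\tag{2.7}$$
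This is possible because $d>3\sigma$ and $(2+2\sigma/(d-\sigma))\kappa_0=2<\tau-1$.

**Lemma 2.2 (Isoperimetric screening).** *Let $Q\le2\lambda_cJ$ and $p>d/(d-\sigma)$. Then*
$$\chi^w\lesssim w+w^{\kappa_0}\chi,\qquad\|\pi^{w,w'}\|_p\lesssim(ww')^{\kappa_0}\|G\|_p.$$

*Proof.* Put $\ell=w^{1/d}$. Under $\mathbb P^w$, the expected total weight of $\Lambda_\ell$ is $O(w)$. Define
$$\nu^w(v)=\mathbb 1\{v\notin\Lambda_\ell\}\sum_{u\in\Lambda_\ell}\mathbb E^w[W_u]Q(v-u).$$
Since $\sigma<1$,
$$\|\nu^w\|_1\lesssim w\ell^{-\sigma}+\sum_{u\in\Lambda_\ell}\operatorname{dist}(u,\Lambda_\ell^c)^{-\sigma}\lesssim\ell^{d-\sigma}=w^{\kappa_0}.$$
Cutting a path at its last exit from $\Lambda_\ell$ gives $G^w\le\nu^w*G$ outside $\Lambda_\ell$. This proves the first bound.

For the second bound it suffices to show that
$$\pi^{w,w'}(x)\lesssim(ww')^{\kappa_0}(1+|x|)^{\sigma-d}+(\nu^w*G*\nu^{w'})(x).$$
Put $\ell'=(w')^{1/d}$. If $|x|\le2(\ell+\ell')$, the first term is bounded below by a constant. Otherwise, cut a path at its last exit from $\Lambda_\ell$ and its next entrance to $x+\Lambda_{\ell'}$. If these are different edges, we obtain the second term. If they coincide, there is an edge between the two boxes. This has probability $O(ww'|x|^{-d-\sigma})$, which is bounded by the first term because $\ell\ell'\le|x|^2$. ∎

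## 3. The graph without long edges

Let $\lambda_T$ be the supremum of those $\lambda$ for which $\chi(\lambda)$, computed with the kernel $\lambda J$, is finite. Taking $Q=0$ in (2.5) gives $\lambda_T>0$, and clearly $\lambda_T\le\lambda_c$. By (2.5), $1/\chi(\lambda)$ is continuous, so it vanishes at $\lambda_T$.

We prove all our results with $\lambda_T$ in place of $\lambda_c$. The lower bound in Theorem 1.1(c) then shows that the two values coincide. From now on, $\lambda\in[\lambda_T/2,2\lambda_T]$.

Define
$$J_r=(J-r^{-d-\sigma})_+,\qquad T(r)=\|J-J_r\|_1.$$
The kernel $J_r$ is supported in $\Lambda_r$ and vanishes for $r\le1$, and $T(r)\asymp r^{-\sigma}$ for $r\ge1$. A subscript $r$ refers to $\omega_r=\omega[\lambda J_r]$. We omit the subscript when $r=\infty$.

**Lemma 3.1 (Growth with the scale).** *For $K<\infty$ and $\eta\in(0,1)$ there is an $r_0$, independent of $\lambda$, such that*
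$$r\ge r_0\ \text{ and }\ \chi_r\le Kr^\sigma\quad\Longrightarrow\quad\partial_r(1/\chi_r)\le(1-\eta)\lambda T'(r).$$

*Proof.* The function $\partial_rJ_r$ is constant on $U_r=\{J>r^{-d-\sigma}\}$, vanishes elsewhere, and sums to $-T'(r)$. Also $|U_r|\asymp r^d$ for large $r$. It therefore suffices to show that the expectation in (2.3), averaged over $y\in U_r$, is at least $(1-\eta)\chi_r^2$.

Fix $\varepsilon>0$. Let $S=\varepsilon(r^d\chi_r)^{1/2}$ and $f_x=W_x(\mathcal W(x)\wedge S)$, computed in $\omega_r$. By (2.6), Lemma 2.2 and (2.7),
$$\chi_r-\mathbb E[f_0]\lesssim\mathbb E\bigl[W^2(1\wedge(W/S))\bigr]+\chi_r^2(\chi_r/S)^s.$$
The right side is $o(\chi_r)$ as $r\to\infty$. Indeed, $S\to\infty$, and $\chi_r(\chi_r/S)^s$ is at most a constant, depending on $K$ and $\varepsilon$, times $r^{\sigma-(d-\sigma)s/2}$.

The variables $f_x$ are increasing in the weights and edges, so Harris' inequality gives $\mathbb E[f_0f_y]\ge\mathbb E[f_0]^2$. Moreover, $\sum_y\mathbb E[f_0f_y;0\leftrightarrow y]\le S^2\chi_r$. The required average is thus at least
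$$\mathbb E[f_0]^2-S^2\chi_r/|U_r|\ge(1-o(1)-C\varepsilon^2)\chi_r^2.$$
Taking $\varepsilon$ small completes the proof. ∎

**Proposition 3.2 (Truncated susceptibility).** *For $r\ge1$, we have $1/(\lambda_TT(r))\le\chi_r(\lambda_T)\lesssim r^\sigma$.*

*Proof.* The lower bound is (2.5). For the upper bound, let $\lambda<\lambda_T$ and $f(r)=1/\chi_r-\lambda T(r)/2$. Choose $K$, independent of $\lambda$, such that $f(r)>0$ implies $\chi_r\le Kr^\sigma$. Take $r_0$ from Lemma 3.1 with $\eta=1/2$.

Since $\chi(\lambda)<\infty$, the function $f$ is positive for large $r$. If it had a largest zero in $[r_0,\infty)$, then to the right of that zero it would be both positive and nonincreasing, which is impossible. Hence $\chi_r\le Kr^\sigma$ for $r\ge r_0$. Monotonicity covers $r\le r_0$. Now let $\lambda\uparrow\lambda_T$. ∎

By (2.5), there is a $c_0>0$ such that
$$\lambda\le\lambda_T+c_0r^{-\sigma}\quad\Longrightarrow\quad\chi_\ell(\lambda)\lesssim\ell^\sigma\ \text{ for all }1\le\ell\le r.\tag{3.1}$$
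We call $(\lambda,r)$, with $r\in[1,\infty]$, *admissible* if it satisfies the left side of (3.1).

**Lemma 3.3 (Spatial estimates).** *There is a $c>0$ such that, for admissible $(\lambda,r)$ and finite $R\in[1,r]$,*
$$\sum_xe^{c|x|/R}G_R(x)\lesssim R^\sigma,\qquad G_r(x)-G_R(x)\lesssim(R+|x|)^{\sigma-d}.\tag{3.2}$$
*In particular, $G_r(x)\lesssim(1+|x|)^{\sigma-d}$.*

*Proof.* Let $b(y)=e^{c|y|/R}-1$. For a simple path from $0$ to $x$ with steps $y_i$, we have $e^{c|x|/R}\le\prod_i(1+b(y_i))$. Expand the product and cut the path at the selected steps. By BK, the sum in (3.2) is at most
$$\sum_{k\ge0}\chi_R^{k+1}\bigl(\lambda\|bJ_R\|_1\bigr)^k.$$
Since $\sigma<1$, we have $\|bJ_R\|_1\lesssim cR^{-\sigma}$ for $c\le1$. The series is therefore at most $2\chi_R$ when $c$ is small.

For $1\le\ell\le\ell'\le(2\ell)\wedge r$, this bound and (2.4) give
$$G_{\ell'}(x)-G_\ell(x)\le\lambda\bigl(G_\ell*(J_{\ell'}-J_\ell)*G_{\ell'}\bigr)(x)\lesssim\ell^{\sigma-d}e^{-c|x|/(2\ell)}.$$
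Summing over $\ell=R,2R,4R,\ldots$ proves the second bound. For the last assertion, take $R=1$. ∎

## 4. Proof of Theorem 1.1(a)

**Proposition 4.1 (Derivative in $\lambda$).** *There is a constant $C_0$ such that $\partial_\lambda\chi_r\gtrsim\chi_r^2$ for all admissible $(\lambda,r)$ with $C_0\le\chi_r<\infty$.*

*Proof.* We work in $\omega=\omega_r$ and omit the subscript $r$. We will find a fixed $R$ such that
$$\frac1{|\Lambda_R|-1}\sum_{0<|y|\le R}\mathbb E\bigl[|\mathcal C(0)||\mathcal C(y)|;0\nleftrightarrow y\bigr]\gtrsim\chi^2.\tag{4.1}$$
By (3.1), a large $C_0$ forces $r$ to be large, so that $J_r\ge J/2$ on $\Lambda_R$. The proposition then follows from (2.3) and $W\ge1$.

Let $\omega'$ be an independent copy of $\omega$, with weights $W'_z$. Between $x$ in $\omega$ and $z$ in $\omega'$, place a Poisson number of *bridges* with mean $\lambda W_xW_z'J_r(x-z)$. Let $\mathcal C(0)$ be the cluster in $\omega$. Call $z$ *blocked* if $z\in\mathcal C(0)$, or if its copy in $\omega'$ has a bridge to $\mathcal C(0)$.

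Given $\mathcal C(0)$, its weights and the blocked set, the weights $W'_z$ of the unblocked vertices are independent and tilted as in (2.2). Hence the expectation in (4.1) is at least the expected number of pairs $(u,v)$ such that $0\leftrightarrow u$ in $\omega$, and $y\leftrightarrow v$ in $\omega'$ through unblocked vertices.

Call a weight *light* if it is at most $\chi^{d/\sigma}$, and call a path light if all its weights are. By Lemma 2.2, $\chi^w\lesssim w^{\kappa_0}\chi$ for light $w$, and $\chi^w\lesssim w$ otherwise. By BK and (2.1), the expected number of vertices joined to $0$ by a light path is at least
$$\mathbb E|\mathcal C(0)|-\mathbb E[(\chi^W)^2;W\text{ not light}]\ge c\chi-C\gtrsim\chi.$$
The expected number of pairs $(u,v)$ with a light path from $0$ to $u$ in $\omega$ and one from $y$ to $v$ in $\omega'$ is therefore at least $c'\chi^2$.

For each such pair choose two light simple paths, and call the pair *bad* if the second path contains a blocked vertex $z'$. In that case some vertex $z$ of the first path is joined to $z'$ by a further path, otherwise disjoint from the first, which lies in $\omega$ except that its last step may be a bridge. Identifying the two copies of $z'$ adds their weights. So, given $W_z=w$ and $W'_{z'}=w'$, this further connection has probability at most $\tilde\pi^{w,w'}(z'-z)$, where $\tilde\pi^{w,w'}=\mathbb E[\pi^{w,w'+W}]$.

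Let $H^w(x)=\mathbb P^w(0\leftrightarrow x)$. Apply BK to the five paths and sum over $u,v,z,z'$. The expected number of bad pairs is at most
$$C\chi^2\,\mathbb E\bigl[(WW')^{\kappa_0}(H^W*\tilde\pi^{W,W'}*H^{W'})(y)\bigr].\tag{4.2}$$

Choose $p\in(d/(d-\sigma),1+s/2)$. Lemmas 2.2 and 3.3 give $\|H^w\|_p\lesssim w^{\kappa_0}$. Since $\tilde\pi^{w,w'}\le1$, they also give
$$\|\tilde\pi^{w,w'}\|_{p/s}\le\|\tilde\pi^{w,w'}\|_p^s\lesssim(ww')^{s\kappa_0}.$$
Define $p_1\in(1,\infty)$ by $1/p_1=(2+s)/p-2$. By Young's inequality and (2.7), the function of $y$ in (4.2) has $\ell^{p_1}$-norm $O(\chi^2)$. Its average over $0<|y|\le R$ is therefore $O(R^{-d/p_1}\chi^2)$. A large fixed $R$ gives (4.1). ∎

Take $r=\infty$ and integrate up to $\lambda_T$. This gives $1/\chi(\lambda)\gtrsim\lambda_T-\lambda$ as $\lambda\uparrow\lambda_T$, and (2.5) gives the reverse bound. By (2.1), this is Theorem 1.1(a) with $\lambda_T$ in place of $\lambda_c$.

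## 5. Screening and the cluster tail

In this section $\lambda\le\lambda_T$. The inequality $\delta>(d+\sigma)/(d-\sigma)$ is equivalent to each of
$$2D<d+\sigma,\qquad\kappa\delta>1.\tag{5.1}$$
For fixed $p\in[1,\delta)$, we also have
$$\mathbb E\bigl[(tW^\kappa)^{1+p}\wedge(tW^\kappa)^3\bigr]\lesssim t^{\delta+1}\qquad(t>0).\tag{5.2}$$
Indeed, when $\delta<2$, equation (1.3) gives $\mathbb P(W^\kappa>x)\lesssim x^{-(\delta+1)}$, and $1+p<\delta+1<3$. When $\delta=2$, we have $3\kappa=\tau_*-1<\tau-1$, so $\mathbb E[W^{3\kappa}]<\infty$.

For $A\ge1$, let $\mathsf S(A)$ denote the screening statement
$$\chi_\ell^w\le C_1w\qquad\text{for all }w,\ell\ge1\text{ with }A\ell^\sigma\le w^{1-\kappa}.$$
The constant $C_1\geq1$ is fixed by the next lemma. We take it to be at least twice the constant in the first bound of Lemma 2.2. No implicit constant below depends on $A$ or $B$.

### 5.1. From the cluster tail to screening

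**Lemma 5.1 (Tail bounds imply screening).** *If $C_1$ is sufficiently large, then for every $B\ge1$,*
$$m(h)\le Bh^{1/\delta}\ \text{ for all }h>0\quad\Longrightarrow\quad\mathsf S\bigl(B^{\delta(1-\kappa)/(\delta-1)}\bigr).$$

*Proof.* Let $w,R\ge1$ satisfy $B^{\delta(1-\kappa)/(\delta-1)}R^\sigma\le w^{1-\kappa}$. By the definition of $\kappa$, this is equivalent to
$$BR^d(wR^{-d-\sigma})^{1/\delta}\le w.\tag{5.3}$$
Split $J_R$ into the layers $J_\ell-J_{\ell/2}$, where $\ell$ runs over the numbers $R,R/2,R/4,\ldots$ that exceed $1$. Let $Y_\ell$ be the $\mathbb P^w$-expected total weight of the clusters of $\omega_\ell\setminus\{0\}$ that are joined to $0$ by an edge of layer $\ell$.

Classify a simple path from $0$ by the layer $\ell$ of its first edge, and cut it at its first edge outside $\omega_\ell$. BK gives
$$\chi_R^w\le w+\sum_\ell Y_\ell\bigl(1+\lambda T(\ell)\chi_R\bigr)\lesssim w+\sum_\ell(R/\ell)^\sigma Y_\ell.\tag{5.4}$$

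Layer $\ell$ joins $0$ to $y$ at rate at most $h_\ell W_y\mathbb 1\{|y|\le\ell\}$, where $h_\ell=\lambda w(\ell/2)^{-d-\sigma}$. A vertex $u$ therefore contributes at most
$$m(h_\ell)\wedge\Bigl(h_\ell\sum_{|y|\le\ell}G_\ell(u-y)\Bigr)$$
to $Y_\ell$. For $b\ge1$, use the first bound when $|u|\le(b+1)\ell$ and the second otherwise. By (3.2) and (5.3),
$$Y_\ell\lesssim(b\ell)^dBh_\ell^{1/\delta}+we^{-cb}\lesssim w\bigl(b^d(\ell/R)^{\sigma+\zeta}+e^{-cb}\bigr),$$
where $\zeta=d-\sigma-(d+\sigma)/\delta>0$. With $b=(R/\ell)^{\zeta/(2d)}$, the sum in (5.4) is $O(w)$. ∎

We record the consequences of $\mathsf S(A)$ that we need. Given $w$, choose $\ell$ by $\ell^\sigma=1\vee(w^{1-\kappa}/A)$. Then $\chi_\ell^w\le C_1w$; this is trivial if $\ell=1$, because $J_1=0$. Also $wT(\ell)\lesssim Aw^\kappa$. Applying (2.4) with $Q=\lambda J_\ell$ gives nonnegative functions $F_1^w$ and $F_2^w$ such that
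$$G^w\le F_1^w+F_2^w*G,\qquad\|F_1^w\|_1\lesssim w,\qquad\|F_2^w\|_1\lesssim Aw^\kappa.\tag{5.5}$$
In the same way,
$$\chi_r^w\lesssim w+Aw^\kappa\chi_r,\qquad M^w\lesssim(1\wedge wh)+Aw^\kappa m\le w^\kappa(h^\kappa+Am).\tag{5.6}$$

### 5.2. From screening to the cluster tail

Let $N(z)$ be the number of green clusters of $\omega\setminus\{z\}$ that are adjacent to $z$. Put
$$\xi=\frac{(\delta+1)(1-\kappa)}{\delta-1}.$$
The next lemma shows that sufficiently long edges of a hub are not redundant. We allow the marks to have mean $h$ at every vertex instead of $hW_x$. The inequalities $M\lesssim M^w\le wM$ remain true for such marks, by concavity in $w$.

**Lemma 5.2 (A hub reaches distinct clusters).** *Assume $\mathsf S(A)$, and fix $C_2<\infty$. For each $v\ge1$ there is a number $k\asymp A^{-\xi}v^\kappa$, independent of $h$, with the following property. If*
$$M^w\le C_2Aw^\kappa M\qquad\text{for all }w\ge1,\tag{5.7}$$
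*then, for all $w\ge v$,*
$$\mathbb E^w[N(0)]\ge kM/2-1,\qquad M^w\gtrsim1\wedge kM.$$
*The implicit constants may depend on $C_2$.*

*Proof.* For a small constant $\eta\in(0,1)$, define $R$ by
$$R^\sigma A^{\delta+1}(vR^{-d})^{\delta-1}=\eta.\tag{5.8}$$
Since $d(\delta-1)>\sigma$, we have $R\ge1$. Let
$$g_0=\lambda c_JvR^{-d-\sigma},\qquad g=g_0\mathbb 1_{\Lambda_R\setminus\{0\}},\qquad k=\|g\|_1,\qquad\mu=g_0R^\sigma.$$
Once $\eta$ is fixed, solving (5.8) gives $k\asymp vR^{-\sigma}\asymp A^{-\xi}v^\kappa$.

Let $\Pi$ be an independent Poisson process on $\mathbb Z^d$ with intensity $g$. Under $\mathbb P$, let $N'$ be the number of green clusters of $\omega$ that meet $\Pi$. The expected number of points of $\Pi$ in green clusters is $kM$. Therefore $\mathbb E[N']\ge kM-\mathcal E$, where
$$\mathcal E=\sum_yg(y)\,\mathbb P\bigl(\mathcal C(y)\text{ is green and meets }\Pi\bigr)$$
is the expected number of those points that share their cluster with another point.

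On the event in this sum, some vertex $z$ has paths to $y$, to a mark and to $\Pi$ that share only $z$. With $\varphi(t)=t\wedge t^2$, BK gives
$$\mathcal E\le\mathbb E\Bigl[M^W\sum_z\varphi\bigl((G^W*g)(z)\bigr)\Bigr].$$
Insert (5.5), and use $\varphi(t+t')\le4\varphi(t)+4\varphi(t')$. For the first part,
$$\sum_z\varphi\bigl((F_1^w*g)(z)\bigr)\lesssim wk(1\wedge wg_0).$$
Since $M^w\le wM$, its contribution is at most $CkM\,\mathbb E[W^2(1\wedge Wg_0)]$.

For the second part, fix $p\in(d/(d-\sigma),\delta)$. For $p'\in\{p,2\}$, (3.2) gives
$$\|G*g\|_{p'}\le\chi_R\|g\|_{p'}+\|G-G_R\|_{p'}\|g\|_1\lesssim\mu R^{d/p'}.$$
As $\varphi(t)\le t^{p'}$, it follows that
$$\sum_z\varphi\bigl((F_2^w*G*g)(z)\bigr)\lesssim R^d\bigl((A\mu w^\kappa)^p\wedge(A\mu w^\kappa)^2\bigr).$$
By (5.7) and (5.2), its contribution is at most $CMR^dA^{\delta+1}\mu^\delta$. Since $k\asymp\mu R^{d-\sigma}$, we obtain
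$$\frac{\mathcal E}{kM}\lesssim\mathbb E[W^2(1\wedge Wg_0)]+R^\sigma A^{\delta+1}\mu^{\delta-1},$$
with a constant independent of $\eta$. By (5.8), the second term is $O(\eta)$ and $g_0\lesssim\eta^{1/(\delta-1)}$. We can thus fix $\eta$ such that $\mathbb E[N']\ge kM/2$. BK also gives $\mathbb E[N'(N'-1)]\le(kM)^2$, so the second moment method yields $\mathbb P(N'\ge1)\gtrsim1\wedge kM$.

At least $N'-\mathbb 1\{\mathcal C(0)\text{ is green}\}$ green clusters of $\omega\setminus\{0\}$ meet $\Pi$. For $w\ge v$ we have $\lambda wW_yJ(y)\ge g(y)$. Under $\mathbb P^w$, the edges at $0$ therefore contain a copy of $\Pi$ that is independent of $\omega\setminus\{0\}$ and its marks. Hence
$$\mathbb E^w[N(0)]\ge\mathbb E[N']-1,\qquad M^w+M\ge\mathbb P(N'\ge1).$$
Since $M\lesssim M^w$, both claims follow. ∎

A hub adjacent to many green clusters is a branch point of the tree that connects the marks. There cannot be many such branch points, and this bounds $m$ from above.

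**Lemma 5.3 (Screening implies tail bounds).** *Let $\delta<2$ and $\lambda<\lambda_T$. If $\mathsf S(A)$ holds, then*
$$m(h)\lesssim A^{\xi(\delta+1)/\delta}h^{1/\delta}\qquad(h>0).$$

*Proof.* We first show that
$$\mathbb E[(N(0)-2)_+]\le h\,m(h).\tag{5.9}$$
All clusters are finite. In a cluster with $n\ge1$ marks, take a minimal subtree containing the marked vertices. It has at most $n$ leaves. A vertex $z$ with $N(z)\ge3$ belongs to this tree and has degree at least $N(z)$ in it. The sum of $(N(z)-2)_+$ over the cluster is therefore at most $n\mathbb 1\{n\ge2\}$.

By translation invariance (mass transport), $\mathbb E[(N(0)-2)_+]$ is at most the expected number of marks at $0$ whose cluster carries another mark. By the Mecke formula this number is $hm(h)$, which proves (5.9).

By (5.6) and (2.1), condition (5.7) holds with a fixed $C_2$ whenever $m\ge h^\kappa$. For $v\ge1$, take the corresponding $k$ from Lemma 5.2, and put $h=c_1kv^{-(\tau-1)}$. Since $k\lesssim v^\kappa$ and $1+\kappa<\tau-1$, we have $h^\kappa\le1/k$ when $c_1$ is small.

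We claim that $m(h)\lesssim1/k$. We may assume that $m(h)\ge1/k$, so that Lemma 5.2 applies. Together with (5.9) and $M\asymp m$, it gives
$$\mathbb P(W\ge v)\bigl(ck\,m(h)-3\bigr)\le h\,m(h).$$
By (1.2), we can choose $c_1$ so small that $h\le ck\,\mathbb P(W\ge v)/2$. Then $m(h)\le6/(ck)$, as claimed.

By (1.3), $h\asymp A^{-\xi}v^{-\kappa\delta}$, and hence
$$1/k\asymp A^\xi v^{-\kappa}\asymp A^{\xi(\delta+1)/\delta}h^{1/\delta}.$$
Varying $v$ and using the monotonicity of $m$ proves the lemma for $h\le cA^{-\xi}$. For larger $h$ it follows from $m\le\mathbb E[W]$. ∎

### 5.3. The contraction

**Proposition 5.4 (Critical bounds).** *At $\lambda_T$, we have $m(h)\lesssim h^{1/\delta}$ for all $h>0$, and $\mathsf S(A)$ holds for some $A<\infty$.*

*Proof.* By Lemma 5.1, it suffices to bound $m$.

*The case $\delta<2$.* Fix $\lambda<\lambda_T$. By Lemma 2.2, $\chi^w\le C_1w$ for $w\ge\chi^{d/\sigma}$. Thus $\mathsf S(A)$ holds with the finite value $A=\chi(\lambda)^{d/\sigma}$. Lemmas 5.3 and 5.1 show that
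$$\mathsf S(A)\quad\Longrightarrow\quad\mathsf S\bigl(CA^{\xi^2}\bigr),$$
where $C\geq1$ does not depend on $\lambda$. By (1.3) and $\tau>3$,
$$\xi=\frac{\delta+2-\tau}{\delta-1}\in(0,1).$$
Iterating gives $\mathsf S(2C^{1/(1-\xi^2)})$. Lemma 5.3 now bounds $m$ uniformly in $\lambda<\lambda_T$, and monotone convergence gives the bound at $\lambda_T$.

*The case $\delta=2$.* Reveal the weights and enumerate the pairs of vertices. Explore $\mathcal C(0)$ by repeatedly examining the first unexamined pair that consists of a discovered vertex $x$ and an undiscovered vertex $y$. Every vertex of the cluster is eventually discovered.

Compare the laws of this exploration under $\lambda=\lambda_T-\varepsilon$ and under $\lambda_T$. Examining $(x,y)$ contributes at most $C\varepsilon^2W_xW_yJ(x-y)$ to the relative entropy of the first law with respect to the second. The pair is examined only if $0$ is connected to $x$ by a path avoiding $y$, an event that does not depend on $W_y$. By the chain rule and Section 4, the total relative entropy is at most $C\varepsilon^2\chi(\lambda)\lesssim\varepsilon$.

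Relative entropy dominates the squared Hellinger distance, so
$$\mathbb P_{\lambda_T}(\mathcal W(0)\ge n)\le2\,\mathbb P_\lambda(\mathcal W(0)\ge n)+C\varepsilon\lesssim\frac1{\varepsilon n}+\varepsilon.$$
For large $n$, take $\varepsilon=n^{-1/2}$. Integrating the resulting tail bound gives $M\lesssim h^{1/2}$, and $m\asymp M$. ∎

## 6. Proofs of Theorems 1.1(b)–(d) and 1.2

We first show that the mean cluster weight in $\omega_r$ is carried by clusters of weight $O(r^D)$ and by connections within distance $O(r)$.

**Lemma 6.1 (Clusters in a box).** *Fix $K,K'\ge1$. Suppose that $\lambda_T\le\lambda\le\lambda_T+K'r^{-\sigma}$ and $\chi_r\le Kr^\sigma$. Then, in $\omega_r$,*
$$\mathbb E\bigl[W_0\mathcal W(0);\mathcal W(0)>S\bigr]\le C(K,K')\bigl(1+r^{\sigma(\delta+1)}S^{1-\delta}\bigr).\tag{6.1}$$
*Let $\mathcal W_L$ be the weight of the cluster of $0$ in the restriction of $\omega_r$ to $\Lambda_L$. There are constants $C_3$, independent of $K$ and $K'$, and $C_4=C_4(K,K')$ such that, for large $r$,*
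$$\mathbb E[W_0(\mathcal W_L\wedge S)]\ge\chi_r/2\qquad\text{when }L\ge C_3Kr\text{ and }S=C_4r^D.\tag{6.2}$$

*Proof.* By (2.4), (5.6) and Proposition 5.4,
$$\chi_r^w(\lambda)\le\chi_r^w(\lambda_T)\bigl(1+(\lambda-\lambda_T)\|J\|_1\chi_r(\lambda)\bigr)\le C(K,K')(w+w^\kappa r^\sigma).$$
Insert this in (2.6), and apply (5.2) with $p=1$ and $t=r^\sigma/S$. This gives (6.1). Since $\chi_r\gtrsim r^\sigma$, the right side of (6.1) is at most $\chi_r/4$ when $S=C_4r^D$ and both $C_4$ and $r$ are large.

A path from $0$ that leaves $\Lambda_L$ has total length at least $L$. Weighting each edge by its length and applying BK gives
$$\mathbb E[W_0(\mathcal W(0)-\mathcal W_L)]\le\frac{\lambda\chi_r^2}L\sum_y|y|J_r(y)\lesssim\frac{Kr}L\,\chi_r.$$
This is at most $\chi_r/4$ when $C_3$ is large, and (6.2) follows. ∎

### 6.1. The critical point

Here $\lambda=\lambda_T$. By Proposition 3.2, Lemma 6.1 applies with a fixed $K$.

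*Proof of Theorem 1.1(b).* The upper bound holds because $\mathbb P(|\mathcal C(0)|\ge n)\le2m(1/n)$.

In $\omega_r$, the mean cluster size is at least $cr^\sigma$. Applying (6.1) with $S$ a large constant multiple of $r^D$ therefore gives
$$\mathbb E[|\mathcal C(0)|\wedge S]\gtrsim r^\sigma\asymp S^{1-1/\delta}$$
for all large $S$. By monotonicity, this also holds in the full graph. By the upper bound, the left side is at most $Cn^{1-1/\delta}+S\,\mathbb P(|\mathcal C(0)|\ge n)$. Taking $S$ to be a large constant multiple of $n$ proves the lower bound. ∎

*Proof of Theorem 1.1(d).* The upper bound is in Lemma 3.3. For the lower bound, we may assume that $|x|$ is large. Put $L=|x|/4$ and $r=L/(C_3K)$.

The clusters of $0$ in $\omega_r|_{\Lambda_L}$ and of $x$ in $\omega_r|_{x+\Lambda_L}$ are independent. Given their weights $\mathcal W_L$ and $\mathcal W_L'$, the full graph joins them by an edge with probability at least
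$$1-\exp\bigl(-c|x|^{-d-\sigma}(\mathcal W_L\wedge S)(\mathcal W'_L\wedge S)\bigr).$$
The exponent is bounded, since $2D<d+\sigma$. By (6.2), $G(x)\gtrsim\chi_r^2|x|^{-d-\sigma}\asymp|x|^{\sigma-d}$, and (2.1) completes the proof. ∎

*Proof of Theorem 1.2.* By (5.6), (5.1) and Proposition 5.4, $M^w\lesssim w^\kappa h^{1/\delta}$ for $h\le1$. Taking $h=1/n$ gives the upper bound.

For the lower bound, use marks with mean $h\le1$ at every vertex. This decreases $M^w$, while $M\gtrsim h^{1/\delta}$ by Theorem 1.1(b). Hence (5.7) holds. Lemma 5.2 with $v=w$, and the upper bound just proved, give
$$c\bigl(1\wedge w^\kappa h^{1/\delta}\bigr)\le\mathbb E^w\bigl[1-e^{-h|\mathcal C(0)|}\bigr]\le Chw^\kappa n^{1-1/\delta}+\mathbb P^w(|\mathcal C(0)|\ge n).$$
For $n\ge w^{\kappa\delta}$, take $h=\varepsilon/n$ with a small fixed $\varepsilon$. Since $\delta>1$, this proves the lower bound. Smaller $n$ are covered by monotonicity. ∎

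### 6.2. The supercritical phase

Let $\lambda=\lambda_T+\varepsilon$ with $\varepsilon>0$ small, and let $\Theta=\mathbb E_\lambda[W_0;|\mathcal C(0)|=\infty]$. By (2.1), $\Theta\asymp\theta(\lambda)$.

*Proof of the upper bound in Theorem 1.1(c).* Condition on the cluster of $0$ at $\lambda_T$, which is finite by part (b), and on its weights. For $0$ to percolate at $\lambda$, an added edge must join this cluster to a vertex that percolates in its complement. By the stochastic domination following (2.2), this has conditional probability at most $1\wedge(\varepsilon\|J\|_1\Theta\,\mathcal W(0))$. Thus, with $m$ evaluated at $\lambda_T$,
$$\Theta\le2m(\varepsilon\|J\|_1\Theta)\lesssim(\varepsilon\Theta)^{1/\delta},$$
so $\Theta\lesssim\varepsilon^{1/(\delta-1)}$. ∎

The lower bound uses two known results.

**(F1)** [19, Section 2] Join finitely many blocks of masses $X_i$ independently, with probabilities $1-e^{-qX_iX_j}$. Let $E_i$ be independent exponential variables with rates $qX_i$. Then the component masses are distributed as the lengths of the excursions above past minima of $t\mapsto\sum_iX_i\mathbb 1\{E_i\le t\}-t$.

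**(F2)** Keep the sites of $\mathbb Z^d$ independently with probability $p_0$, and join kept sites at distance $j$ independently with probability $1-\exp(-bj^{-d-\sigma})$, where $\sigma<1$. If $p_0$ is close to $1$ and $b$ is large, then the origin percolates with positive probability. For $d=1$ this is the site–bond theorem of Newman and Schulman [20]. For $d\ge2$ the nearest-neighbor edges suffice.

*Proof of the lower bound in Theorem 1.1(c).* There are three steps.

*Finding a scale with large susceptibility.* Define $r_1$ by $\varepsilon=c_0r_1^{-\sigma}$. By Propositions 3.2 and 4.1,
$$1/\chi_{r_1}(\lambda)\le\lambda_TT(r_1)-c\varepsilon\le(1-2\eta)\lambda T(r_1)$$
for some $\eta\in(0,1/2)$ independent of $\varepsilon$. Choose $C_5$ such that $T(C_5r)<\eta T(r)$ for all $r\ge1$. Let $K$ be a large constant, to be fixed below. By (3.1), $\chi_{r_1}<Kr_1^\sigma$.

If $\chi_r\le Kr^\sigma$ held throughout $[r_1,C_5r_1]$, then for small $\varepsilon$ Lemma 3.1 would give
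$$1/\chi_{C_5r_1}\le(1-2\eta)\lambda T(r_1)-(1-\eta)\lambda\bigl(T(r_1)-T(C_5r_1)\bigr)<0.$$
By continuity of $1/\chi_r$, there is therefore an $r\in[r_1,C_5r_1]$ with $\chi_r=Kr^\sigma$. Apply Lemma 6.1 at this scale, with $L=\lceil C_3Kr\rceil$ and $S=C_4r^D$.

*Producing a heavy cluster in a box.* Let $X_i$ be the cluster weights of $\omega_r$ restricted to $\Lambda_{2L}$. Between distinct vertices of this box, the kernel $\lambda(J-J_r)$ of the remaining edges is at least $q=\lambda c_J(4L)^{-d-\sigma}$. These edges thus dominate the graph in (F1). Put
$$t_0=\frac1{qS},\qquad Y=\sum_iX_i\mathbb 1\{E_i\le t_0\}.$$
Then $Y$ is distributed as the total weight of the green clusters of $\omega_r|_{\Lambda_{2L}}$, with $h=1/S$. Applying (6.2) at each vertex of $\Lambda_L$ gives
$$\mathbb E[Y]\ge\frac{|\Lambda_L|\chi_r}{4S}\ge cK^{1-\sigma}t_0,$$
where $c$ does not depend on $K$. Fix $K$ so that $\mathbb E[Y]\ge4t_0$.

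By BK, pairs of vertices in different green clusters contribute at most $\mathbb E[Y]^2$ to $\mathbb E[Y^2]$. Hence
$$\operatorname{Var}(Y)\le|\Lambda_{2L}|\chi_r\lesssim r^{d+\sigma}=o(t_0^2),$$
because $t_0\asymp r^{d+\sigma-D}$ and $2D<d+\sigma$. Thus $Y\ge3t_0$ with probability tending to $1$ as $\varepsilon\downarrow0$. On this event, the walk in (F1) is positive on $[t_0,3t_0)$. So the full graph restricted to $\Lambda_{2L}$ has a cluster of weight at least $2t_0$ with probability tending to $1$.

*Joining the boxes.* Tile $\mathbb Z^d$ by translates of $\Lambda_{2L}$. Call a box *good* if it contains such a cluster, and select one such cluster in each good box. Boxes are good independently. Given the weights and the edges inside all boxes, selected clusters in boxes $j$ steps apart are joined independently, with probability at least $1-\exp(-cqt_0^2j^{-d-\sigma})$. Here $qt_0^2\asymp r^{d+\sigma-2D}\to\infty$.

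By (F2), with probability bounded away from zero, $\Lambda_{2L}$ is good and its selected cluster lies in an infinite cluster. Translation invariance now gives
$$\Theta\gtrsim\frac{t_0}{|\Lambda_{2L}|}\asymp r^{\sigma-D}=r^{-\sigma/(\delta-1)}\asymp\varepsilon^{1/(\delta-1)}.\qquad∎$$

In particular, $\theta(\lambda)>0$ for every $\lambda>\lambda_T$. Hence $\lambda_T=\lambda_c$, and Theorems 1.1 and 1.2 are proved.
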